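\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\def\AA{{\mathbb A}}
\def\EE{{\mathbb E}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cT{{\mathcal T}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\llp{\mathopen{(\!(}}
\def\rrp{\mathclose{)\!)}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{introthm}{Theorem}
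\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{setting}[subsubsection]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[The divisor bound for polynomial systems]{A determinant method for jets and the divisor bound for polynomial systems over $\FF_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a system of polynomial equations over $\FF_q[t]$ has at most $q^{r+Cn/\log(nq)}$ solutions of degree less than $n$ with a space of first order deformations of dimension at most $r$. The constant $C$ depends only on the number of unknowns and on the degree of the equations. The error term is the maximal order of the divisor function, and it is optimal for every $q$. We deduce that every Fano variety over $\FF_q(t)$ has at most $B^{1+C/\log\log B}$ free points of anticanonical height at most $B$.
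\end{abstract}

\maketitle

\section{Introduction}

The determinant method of Bombieri and Pila \cite{BP} bounds the number of integral points of bounded height on a variety in terms of its degree and dimension. In answer to a question of Cilleruelo and Shparlinski \cite{CS}, Sedunova \cite{Sed} carried the method over to $\FF_q[t]$, and Cluckers, Forey and Loeser \cite{CFL} obtained bounds that are uniform in $q$ in large characteristic. The exponent in such bounds is dictated by the worst variety of the given degree. One expects the true exponent of a variety to be governed by the deformations of its points. In this paper we prove an upper bound of this kind, with the best possible error term, for all varieties and all finite fields. We first state the counting results and then describe the method.

\subsection{Point counting in function fields}

We use the notation of \cite{CFL}. Thus $\FF_q[t]_n$ is the space of polynomials of degree less than $n$. If $X\subseteq\AA^m$ is given by equations $F_a=0$ with coefficients in $\FF_q\llp t\rrp$, then $X(\FF_q[t])_n$ is the set of solutions in $\FF_q[t]_n^m$. For such a solution $x$, put
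\[
T_x=\{v\in\FF_q[t]_n^m\mid dF_a(x)v=0\text{ for all }a\}.
\]
This is the Zariski tangent space at $x$ of the $\FF_q$-scheme $X_n$ of solutions of degree less than $n$. Our main result is the following; Theorem \ref{thm:main} allows a different degree bound for each unknown.

\begin{introthm}\label{A}
Let $m$ and $\delta$ be positive integers. There is a constant $C=C(m,\delta)$ such that for every prime power $q$, all integers $n\geq1$ and $r\geq0$, and every $X\subseteq\AA^m_{\FF_q\llp t\rrp}$ given by equations of degree at most $\delta$,
\[
\#\{x\in X(\FF_q[t])_n\mid\dim T_x\leq r\}\leq q^{\,r+Cn/\log(nq)}.
\]
\end{introthm}

For the hyperbola $xy=f$ one is counting divisors of $f$. With $q$ fixed and $B=q^n$, the error factor is $B^{O(1/\log\log B)}$, as in Wigert's bound \cite{Wig} for the divisor function. The hyperbola shows that Theorem \ref{A} is optimal, apart from the value of $C$, for every $q$ and all large $n$ (Proposition \ref{prop:optimal}). So, up to the constant in the exponent, no system of equations has more nondegenerate solutions than the divisor problem. The same bound holds for congruences, uniformly in the modulus (Corollary \ref{cor:congruences}).

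For an irreducible plane curve of degree $\delta$, the bound of \cite{CFL} is $Cn^2q^{\lceil n/\delta\rceil}$. It has since been refined, and the method has been developed in all characteristics, by Vermeulen \cite{Ver}, Paredes and Sasyk \cite{PS}, and Binyamini, Cluckers and Kato \cite{BCK}. The curve $y=x^\delta$ shows that the exponent $n/\delta$ cannot be lowered in general. Theorem \ref{A} says where this exponent comes from. At a smooth point of a plane curve where the slope $dy/dx\in\PP^1(\FF_q(t))$ has height $h$, one has $\dim T_x=\max(0,n-h)$. Hence, on any plane curve of degree $\delta$, the smooth points with a slope of height at least $n$ number at most $q^{Cn/\log(nq)}$.

The only earlier bound of the same generality that we know in the literature is $\delta^{mn}q^r$, which comes from B\'ezout's inequality on $X_n$. Counting through the dimension or the tangent spaces of such schemes is used, for instance, by Glas \cite{Glas} and by Bag, Baier, Chakraborty and Lynch \cite{BBCL}. B\'ezout's inequality gives Theorem \ref{A} when $q\geq n$. For fixed $q$ it loses a power of $B$, and for $q\leq\delta$ it is trivial.

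The theorem is stated in terms of tangent spaces, and we do not prove that $\dim T_x$ can be replaced by the local dimension at singular points of $X_n$. The proof differentiates with respect to $t$, so it gives nothing over $\ZZ$.

\subsection{Free points on Fano varieties}

Let $X$ be a smooth Fano variety over $\FF_q(t)$. The conjecture of Batyrev and Manin \cite{BM} predicts $O(B^{1+\varepsilon})$ points of anticanonical height at most $B$ once the accumulating points are removed. Peyre \cite{Pey} proposed to remove them by a condition on the slopes of the tangent space. Given a projective embedding, the tangent space at a rational point $x$ extends to a vector bundle $\cT_x$ on $\PP^1$. We call $x$ \emph{free} if $\cT_x$ is generated by its sections. For $X$ defined and embedded over $\FF_q$, these are the free rational curves in the usual sense.

\begin{introthm}\label{B}
Let $q$ be a prime power, let $X\subseteq\PP^m$ be a smooth Fano variety over $\FF_q(t)$, and let $H$ be an anticanonical height. There is a constant $C$ such that for all $B\geq3$,
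\[
\#\{x\in X(\FF_q(t))\mid x\text{ is free and }H(x)\leq B\}\leq B^{1+C/\log\log B}.
\]
\end{introthm}

For several families of Fano varieties, Glas \cite{Glas} obtains exponents that tend to $1$ as $q\to\infty$, without a freeness condition. Theorem \ref{B} concerns only the free points, but it gives the conjectured exponent for all Fano varieties and every $q$. It follows from Theorem \ref{thm:projective}, which applies to all smooth projective varieties.

\subsection{A determinant method for jets}

Theorem \ref{A} is deduced from the following statement, which is Theorem \ref{thm:framed}. The degree of a matrix over $\FF_q(t)$ is the largest order of pole of its entries at $t=\infty$.

\begin{introthm}\label{C}
Let $A\geq2$ and $N\leq A$. Let $\Phi:\AA^N\to\AA^N$ be a polynomial map over $\FF_q(t)$ of degree at most $A$, with $\det D\Phi\in\FF_q(t)^\times$. For $n\geq2$, there are at most $q^{C(A)n/\log n}$ pairs $(\xi,b)\in\FF_q[t]^N\times\SL_N(\FF_q[t])$ of degree at most $An$ for which $\Phi(\xi)$, $D\Phi(\xi)b$ and $(D\Phi(\xi)b)^{-1}$ have degree at most $A$.
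\end{introthm}

We apply the determinant method, in Heath-Brown's non-Archimedean form \cite{HB}, to the derivatives of $(\xi,b)$ of order less than $R$, where $R$ is a small power of $n$. A congruence modulo $P^{2R}$ implies a congruence modulo $P^R$ for all these derivatives at once. We weight the derivatives according to their order. The gain in divisibility of the determinant is then a harmonic sum, of size $\log R$, while the matrix $b$ lets us bound the degree of the determinant with no such factor. This is the source of the denominator $\log n$.

The weights and the harmonic sum are those of the jet differentials of Green and Griffiths \cite{GG}; see also Demailly \cite{Dem}. Auxiliary polynomials in the derivatives of an unknown polynomial were recently used by Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} to list decode Reed--Solomon codes up to capacity in large characteristic.

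One auxiliary differential equation is far from enough for Theorem \ref{C}: we need most of the derivatives to become algebraically dependent on the others. We must therefore work on the variety cut out by all the auxiliary equations. This variety depends on the congruence class, so it may be very singular modulo the primes we want to use. We show in Proposition \ref{prop:selection} that for a random set of primes it can be chosen smooth modulo many of them, at the point under consideration. The reason is that it seldom changes when one prime is forgotten. Comparing moduli that differ by one prime is an idea from Salberger's global determinant method \cite{Sal}. The random choices in our proof are modelled on Montanari's pinning lemma \cite{Mon} and on min-wise hashing \cite{Bro}.

Section \ref{sec:selection} constructs the variety just described. Section \ref{sec:jets} contains the determinant estimates and the proof of Theorem \ref{C}. Theorems \ref{A} and \ref{B} are proved in Sections \ref{sec:points} and \ref{sec:free}.

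\section{Varieties through congruence classes}\label{sec:selection}

Throughout, $k=\FF_q$, $K=k(t)$, and $\Kb$ is an algebraic closure of $K$. A \emph{prime} is a monic irreducible element of $k[t]$. There are at least $q^d/(2d)$ primes of degree $d$. In this section and the next, varieties are taken over $\Kb$. For $T\subseteq\Kb^\nu$, let $I_D(T)$ be the space of polynomials in $\Kb[u_1,\dots,u_\nu]$ of degree at most $D$ that vanish on $T$, and let $Z_D(T)$ be its zero set.

\subsection{Equations of small degree}

We use two classical estimates. If $Z\subseteq\AA^\nu$ is defined by polynomials of degree at most $D$, the degrees of its irreducible components add up to at most $D^\nu$ \cite{Hei}. If $W$ is irreducible of dimension $e$, then by \cite{Cha} the polynomials of degree at most $D$ restrict to a space of functions on $W$ of dimension at most
\begin{equation}\label{eq:chardin}
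\deg W\binom{D+e}{e}\leq(D+1)^e\deg W.
\end{equation}
The next lemma rests on the complementary lower bound of Chardin and Philippon \cite{CP}, whose proof we recall in the case needed.

\begin{lem}\label{lem:equations}
Let $Z\subseteq\AA^\nu$ be defined by polynomials of degree at most $D$, and let $W$ be an irreducible component of $Z$ of codimension $c$. Put $D'=4\nu^2D$.
\begin{enumerate}
\item The differentials of the elements of $I_{D'}(W)$ have rank $c$ at the generic point of $W$.
\item If $W'\neq W$ is a component of $Z$ of codimension $c$ with $\deg W'\geq\frac12\deg W$, then some element of $I_{D'}(W)$ does not vanish on $W'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fp$ be the ideal of $W$ and $e=\nu-c$. If (2) fails, let $\fq$ be the ideal of $W\cup W'$. If (1) fails, $I_{D'}(W)$ maps into a hyperplane of the generic fibre of $\fp/\fp^2$, and we let $\fq$ be the preimage in $\fp$ of this hyperplane; it is $\fp$-primary of length $2$. In both cases $I_{D'}(W)\subseteq\fq\subseteq\fp$. In particular $\fq$ contains the equations of $Z$. The scheme $Y$ defined by $\fq$ has pure dimension $e$ and degree at least $\frac32\deg W$.

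Take general linear coordinates and put $F=\Kb(u_1,\dots,u_e)$. The generic fibre $Y_F\subseteq\AA^c_F$ has length $\deg Y$ and is supported at isolated points of $Z_F$. These points are also isolated zeros of $c$ general linear combinations $f_1,\dots,f_c$ of the equations of $Z$. Let $\Lambda$ be the product of the local rings of the scheme $\{f_1=\dots=f_c=0\}\subseteq\AA_F^c$ at these points. In the coordinates $z=(u_{e+1},\dots,u_\nu)$, write $f_i(z')-f_i(z)=\sum_ja_{ij}(z,z')(z'_j-z_j)$ with $\deg a_{ij}<D$. By Scheja and Storch \cite[\S3]{SS}, the element $\det(a_{ij})$ of $\Lambda\otimes_F\Lambda$ induces a bijection $\operatorname{Hom}_F(\Lambda,F)\to\Lambda$. So $\Lambda$, and hence its quotient $\cO(Y_F)$, is spanned by monomials in $z$ of degree at most $cD$.

Multiply a basis of such monomials by the monomials in $u_1,\dots,u_e$ of degree at most $D'-cD$. We obtain
\[
\deg Y\binom{D'-cD+e}{e}\geq\frac32\Big(1-\frac{cD}{D'}\Big)^e\deg W\binom{D'+e}{e}\geq\frac98\deg W\binom{D'+e}{e}
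\]
polynomials of degree at most $D'$ that are linearly independent modulo $\fq$. As $\fq$ and $\fp$ agree in these degrees, this contradicts \eqref{eq:chardin}.
\end{proof}

\subsection{Good primes}

\begin{defn}
Let $W\subseteq\AA^\nu$ be irreducible of codimension $c$ and let $x\in W\cap k[t]^\nu$. A prime $P$ is \emph{good} for $(W,x)$ if there are polynomials $f_1,\dots,f_c$ over $k[t]$, vanishing on $W$, whose Jacobian matrix at $x$ has rank $c$ modulo $P$.
\end{defn}

If a good prime exists, then $x$ is a smooth point of $W$, and the $f_i$ define $W$ near $x$.

\begin{prop}\label{prop:selection}
Let $\nu\geq2$ and $D_0,d,M_1,n'$ be positive integers. Put
\[
D_\ell=(4\nu^3)^\ell D_0,\qquad G=D_{\nu+1}^\nu,\qquad M=(\nu+1)M_1,
\]
and assume that
\begin{equation}\label{eq:hyp}
M_1\geq16(\nu+1)^2(1+\log_2G)^2,\qquad q^d\geq32(G^2n'+dM).
\end{equation}
Let $S\subseteq k[t]^\nu$ be a nonempty set of points of degree at most $n'$. For each prime $P$ of degree $d$, let $\sim_P$ be an equivalence relation on $S$ with at most $\kappa$ classes. Then there are a subset $T\subseteq S$, a point $x\in T$, an irreducible variety $W\supseteq T$ of degree at most $G$, and a set $\cP$ of at least $M/2$ primes of degree $d$, such that
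\begin{enumerate}
\item $\#S\leq4(2G)^{\nu+1}\kappa^{2M}\,\#T$;
\item $I_{D_0}(T)=I_{D_0}(W)$;
\item each $P\in\cP$ is good for $(W,x)$, and $y\sim_Px$ for all $y\in T$.
\end{enumerate}
\end{prop}

\begin{proof}
We make the following choices, uniformly at random and independently: a point $x\in S$; primes $P_1,\dots,P_{2M}$ of degree $d$; and, for $1\leq\ell\leq\nu+1$, an integer $\tau_\ell$ with
\[
M+(\ell-1)M_1\leq\tau_\ell<M+\ell M_1
\]
and a total order $\prec_\ell$ on the finite set of all components of all $Z_{D_\ell}(T)$ with $T\subseteq S$. If $x\in T$, the \emph{selected component} of $Z_{D_\ell}(T)$ is defined as follows. Among the components through $x$, keep those of largest dimension. Among these, keep those $W$ for which $\lfloor\log_2\deg W\rfloor$ is smallest, and call them the candidates. Select the first candidate for $\prec_\ell$.

\smallskip
\emph{The construction.} Start from $W_0=Z_0=\AA^\nu$. For $1\leq\ell\leq\nu+1$, suppose that $W_{\ell-1}\ni x$ is a component of a set $Z_{\ell-1}$ defined in degree at most $D_{\ell-1}$. Let $\Sigma_\ell\subseteq W_{\ell-1}$ be the locus where the differentials of $I_{D_\ell/\nu}(W_{\ell-1})$ have rank less than the codimension of $W_{\ell-1}$. By Lemma \ref{lem:equations}(1), some Jacobian minor, of degree at most $D_\ell$, vanishes on $\Sigma_\ell$ but not on $W_{\ell-1}$. Put $Y_\ell=\Sigma_\ell$ if $x\in\Sigma_\ell$, and $Y_\ell=W_{\ell-1}$ otherwise. Define
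\[
T_\ell=\{y\in S\cap Y_\ell\mid y\sim_{P_j}x\text{ for all }j\leq\tau_\ell\},\qquad Z_\ell=Z_{D_\ell}(T_\ell),
\]
and let $W_\ell$ be the selected component of $Z_\ell$.

Since $T_\ell\subseteq Z_{\ell-1}$, we have $Z_\ell\subseteq Z_{\ell-1}$, so $\dim W_\ell\leq\dim W_{\ell-1}$. In case of equality, $W_\ell$ is a component of $Z_{\ell-1}$ through $x$, and $\deg W_\ell\geq\frac12\deg W_{\ell-1}$ by the selection rule. All of $I_{D_\ell}(W_{\ell-1})$ vanishes on $W_\ell$, so Lemma \ref{lem:equations}(2) gives $W_\ell=W_{\ell-1}$. Hence there is a first $\ell\leq\nu+1$ with $W_\ell=W_{\ell-1}$. For this $\ell$, put $W=W_\ell$ and $T=T_\ell$. Then $T\subseteq W\subseteq Z_{D_\ell}(T)$, which means that $I_{D_\ell}(T)=I_{D_\ell}(W)$. This gives (2), and it shows that $x\notin\Sigma_\ell$.

By Cramer's rule, $I_{D_\ell/\nu}(W)=I_{D_\ell/\nu}(T)$ has a basis whose coefficients are, up to sign, minors of the matrix of values of monomials on $T$. These minors have size less than $G$, and the entries have degree at most $n'D_\ell/\nu$. As $x\notin\Sigma_\ell$, some Jacobian minor of this basis, of size $\operatorname{codim}W$, is nonzero at $x$. Its value has degree at most $GD_\ell n'\leq G^2n'$. Therefore
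\begin{equation}\label{eq:fewbad}
\text{at most $G^2n'/d$ primes of degree $d$ fail to be good for $(W,x)$.}
\end{equation}

\smallskip
\emph{Forgetting a prime.} Fix $i\leq M$. Run the construction again with the condition $y\sim_{P_i}x$ omitted at every step. This gives varieties $W'_\ell$ and $Y'_\ell$ that do not depend on $P_i$. We claim that
\begin{equation}\label{eq:stable}
\Pr(W'_\ell\neq W_\ell\text{ for some }\ell)\leq1/16.
\end{equation}
Fix $\ell$, and for $M+(\ell-1)M_1\leq\tau\leq M+\ell M_1$ put
\[
Z(\tau)=Z_{D_\ell}\big(\{y\in S\cap Y'_\ell\mid y\sim_{P_j}x\text{ for all }j\leq\tau,\ j\neq i\}\big).
\]
If the two runs first differ at step $\ell$, then adding the condition $y\sim_{P_i}x$ to the definition of $Z(\tau_\ell)$ changes its selected component. Neither $P_i$ nor $P_{\tau_\ell+1}$ enters into $Y'_\ell$ or $Z(\tau_\ell)$. Exchanging these two primes, we see that the last event has the same probability as the event that $Z(\tau_\ell)$ and $Z(\tau_\ell+1)$ have different selected components.

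The decreasing sequence $Z(\tau)$ is independent of $\tau_\ell$ and $\prec_\ell$, so we may regard it as fixed. Along it, the pair $(-\dim,\lfloor\log_2\deg\rfloor)$ attached to the candidates is lexicographically nondecreasing, and takes at most $(\nu+1)(1+\log_2G)$ values. While this pair is constant, the set of candidates can only shrink. If it passes from $a$ to $a'$ elements, the selected component changes with probability $1-a'/a\leq\log(a/a')$. As $a\leq G$, the expected number of changes along the whole sequence is at most $(\nu+1)(1+\log_2G)^2$. Dividing by $M_1$, summing over $\ell$ and using \eqref{eq:hyp}, we get \eqref{eq:stable}.

\smallskip
\emph{Conclusion.} By \eqref{eq:fewbad} applied to the second run, $P_i$ fails to be good for the outcome of that run with probability at most $2G^2n'/q^d$. It equals another $P_j$ with $j\leq M$ with probability at most $2dM/q^d$. By \eqref{eq:hyp} and \eqref{eq:stable}, with probability at least $7/8$ the prime $P_i$ is good for $(W,x)$ and is not repeated among $P_1,\dots,P_M$. By Markov's inequality, with probability at least $3/4$ this holds for at least $M/2$ indices $i\leq M$, which gives (3).

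Finally, fix all the random choices except $x$. The set $T$ is determined by the classes of $x$ for $P_1,\dots,P_{2M}$ and, at each step, by one of two choices for $Y_\ell$ and one of at most $G$ choices for $W_\ell$. So there are at most $(2G)^{\nu+1}\kappa^{2M}$ possible sets $T$. Since $x\in T$, (1) fails with probability at most $1/4$. Hence some outcome satisfies (1), (2) and (3).
\end{proof}

\section{The determinant method for jets}\label{sec:jets}

\subsection{Framed sets}

For $f\in K$, let $\deg f$ be the order of its pole at infinity. The degree of a vector or matrix is the maximum over its entries.

\begin{defn}
Let $A,n\geq2$ and $1\leq N\leq A$ be integers. A set $S$ of pairs $w=(\xi,b)\in k[t]^N\times\SL_N(k[t])$ is \emph{$(A,n)$-framed} if there is a polynomial map $\Phi:\AA^N_K\to\AA_K^N$ of degree at most $A$, with $\det D\Phi\in K^\times$, such that for all $(\xi,b)\in S$, with $h=D\Phi(\xi)b$,
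\[
\deg\xi,\ \deg b\leq An,\qquad\deg\Phi(\xi),\ \deg h,\ \deg h^{-1}\leq A.
\]
\end{defn}

\begin{thm}\label{thm:framed}
An $(A,n)$-framed set has at most $q^{Cn/\log n}$ elements, where $C$ depends only on $A$.
\end{thm}

We fix $S$ and $\Phi$ for the whole section. Implied constants depend only on $A$. We view $w$ as the $N\times(N+1)$ matrix $(\xi\,|\,b)$, and put $N'=N(N+1)$.

The Hasse derivatives of $f\in K$ are defined by $f(t+s)=\sum_j(\partial_jf)s^j$. They preserve $k[t]$, and $\deg\partial_jf\leq\deg f$, as one sees by expanding $f$ at infinity. Put
\[
\jet_Q(w)=(\partial_jw)_{0\leq j<Q}\in k[t]^{N'Q}.
\]
The coordinates on $\AA^{N'Q}$ corresponding to $\partial_jw$ are said to have \emph{order} $j$. Let $P$ be a prime. Since $P$ is separable, $\jet_Q(w)$ modulo $P$ determines $w$ modulo $P^Q$. By the Leibniz rule, $w$ modulo $P^{2Q}$ determines $\jet_Q(w)$ modulo $P^Q$.

\subsection{Sparse sets}

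\begin{defn}
Let $Q$ and $1/\rho$ be powers of $2$ with $1\leq1/\rho\leq Q$, let $E\geq2$ be an integer, and put $r=\rho N'Q$. A set $T\subseteq S$ is \emph{$(Q,\rho,E)$-sparse} if any $r+1$ of the coordinates of $\jet_Q$ satisfy on $T$ a nonzero polynomial relation over $\Kb$ of degree less than $E$ in each variable.
\end{defn}

This property passes to subsets, and it is vacuous for $\rho=1$. For an irreducible $W\subseteq\AA^{N'R}$ and $Q\leq R$, let $\rho_W(Q)$ be the transcendence degree on $W$ of the coordinates of order less than $Q$, divided by $N'Q$.

\begin{lem}\label{lem:makesparse}
Suppose that $\jet_R(T)\subseteq W$, that $\deg W\leq G$, and that $\rho_W(Q)\leq\rho/2$. Then $T$ is $(Q,\rho,E)$-sparse for every $E\geq(r+1)G^{2/r}$, where $r=\rho N'Q$.
\end{lem}

\begin{proof}
The closure of the projection of $W$ to $r+1$ coordinates of order less than $Q$ has dimension at most $r/2$ and degree at most $G$. By \eqref{eq:chardin}, the $E^{r+1}$ monomials in question span on it a space of dimension at most $G((r+1)E)^{r/2}\leq E^r$.
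\end{proof}

\begin{lem}\label{lem:residues}
Let $T$ be $(Q,\rho,E)$-sparse and let $P$ be a prime of degree $d$. Then $T$ meets at most $(2N'QE)^{N'Q}q^{\rho N'Qd}$ classes modulo $P^Q$.
\end{lem}

\begin{proof}
Choose one point in each class. Their jets are distinct modulo $P$. Lifting Lagrange polynomials from the field $k[t]/P$, we find equally many polynomials of degree less than $N'Qq^d$ that are linearly independent on $\jet_Q(T)$.

Fix a monomial order refining the degree, and consider the monomials that are not, on $\jet_Q(T)$, linear combinations of smaller ones. Their divisors have the same property, so by sparsity each of them has at most $\rho N'Q$ exponents that are at least $E$. Those of degree less than $N'Qq^d$ span all polynomials of such degree on $\jet_Q(T)$, and there are at most $(2E)^{N'Q}(N'Qq^d)^{\rho N'Q}$ of them.
\end{proof}

\subsection{Divisibility of determinants}

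Let $W\subseteq\AA^\nu$ be irreducible and let $x$ be a smooth point of $W$. For a finite-dimensional space $V$ of regular functions on $W$, put
\[
\sigma_x(V)=\sum_{a\geq1}\dim\{f\in V\mid\ord_xf\geq a\}.
\]
The first lemma is the usual local estimate of the determinant method, as in \cite{HB}.

\begin{lem}\label{lem:local}
Let $P$ be good for $(W,x)$. Let $g_1,\dots,g_H$ be polynomials over $k[t]$ that restrict to a basis of $V$, and let $x_1,\dots,x_H\in W\cap k[t]^\nu$ be congruent to $x$ modulo $P^R$, with $R\geq1$. Then $P^{R\sigma_x(V)}$ divides $\det(g_i(x_l))$.
\end{lem}

\begin{proof}
Let $\cO_P$ be the completion of $k[t]$ at $P$. By the implicit function theorem, some $\dim W$ of the coordinates of $u-x$ form local parameters $\tau$ at $x$, in which the $g_i$ have Taylor series with coefficients in $\cO_P$. These series give the values $g_i(x_l)$ at arguments $\tau_l\equiv0\bmod P^R$. By the Cauchy--Binet formula, the determinant is a convergent sum, over sets $\Gamma$ of $H$ exponents, of a minor of the matrix of Taylor coefficients times $\det(\tau_l^\gamma)_{\gamma\in\Gamma,\,l}$. If the minor is nonzero, then for each $a$ the set $\Gamma$ has at least $\dim\{f\in V\mid\ord_xf\geq a\}$ elements with $|\gamma|\geq a$. Hence $\sum_{\gamma\in\Gamma}|\gamma|\geq\sigma_x(V)$.
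\end{proof}

The second is a filtration argument of the kind used by Autissier \cite{Aut}. It holds for every $\mu$, however large the degree of $W$ may be.

\begin{lem}\label{lem:orders}
Let $(V_\mu)_{\mu\in\ZZ}$ be an increasing family of finite-dimensional spaces of regular functions on $W$, with $V_\mu=0$ for $\mu<0$. Let $J$ be a set of coordinates forming a transcendence basis of $\Kb(W)$. Suppose that $uV_\mu\subseteq V_{\mu+\omega(u)}$ for $u\in J$ and all $\mu$, where the $\omega(u)$ are positive integers. Then at every smooth point $x$,
\[
\sigma_x(V_\mu)\geq\sum_{u\in J}\sum_{e\geq1}\dim V_{\mu-e\omega(u)}.
\]
\end{lem}

\begin{proof}
The function $x\mapsto\sigma_x(V_\mu)$ is upper semicontinuous on the smooth locus, so we may take $x$ general. Then the functions $\tau_u=u-u(x)$, for $u\in J$, form a system of parameters at $x$. The completed local ring is regular, hence free over $\Kb[[\tau]]$, with a finite basis $(\epsilon_l)$. Order the terms $\tau^\gamma\epsilon_l$ by $|\gamma|$, then lexicographically in $\gamma$, then by $l$. The smallest terms of the nonzero elements of $V_\mu$ form a set $\Gamma_\mu$ of cardinality $\dim V_\mu$.

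A function with smallest term $\tau^\gamma\epsilon_l$ vanishes to order at least $|\gamma|$, so $\sigma_x(V_\mu)\geq\sum_{\Gamma_\mu}|\gamma|$. Moreover $\tau_u^e\Gamma_{\mu-e\omega(u)}\subseteq\Gamma_\mu$, so at least $\dim V_{\mu-e\omega(u)}$ elements of $\Gamma_\mu$ have $\gamma_u\geq e$. Sum over $u$ and $e$.
\end{proof}

\subsection{Degree of determinants}

We now choose the spaces $V_\mu$. The derivatives are grouped in blocks of length $Q$, and only the first block will contribute significantly to the degree of the determinant.

\begin{setting}\label{setting}
Let $Q<R$ be powers of $2$, and $\nu=N'R$. Let $u_j$ be the matrix of coordinates of order $j$ on $\AA^\nu$, and write
\[
w(s)=\sum_{j<R}u_js^j=\sum_{0\leq i<R/Q}s^{Qi}w_i,\qquad w_i=(\xi_i\,|\,b_i),
\]
with $w_i$ of degree less than $Q$ in $s$. By the \emph{coefficients} of a matrix of series in $s$ we mean the coefficients of $1,s,\dots,s^{Q-1}$ in its entries. Let $W\subseteq\AA^\nu$ be an irreducible variety on which $\det b_0\equiv1\bmod s^Q$.

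For $i\geq1$ put $y_i=\adj(b_0)w_i$. The \emph{generators} are the following $\nu$ polynomials over $k$:
\begin{itemize}
\item the coefficients of $w_0$, of weight $1$, called the base generators;
\item the coefficients of the first column of $y_i$, of weight $(20i-16)A^2$;
\item the coefficients of the other columns of $y_i$, of weight $(20i-12)A^2$.
\end{itemize}
Let $V_\mu$ be the space of functions on $W$ spanned by the monomials in the generators of weight at most $\mu$, and let $H(\mu)=\dim V_\mu$. These monomials have degree at most $\mu$ in the coordinates.

Fix a monomial order refining the weight. Let $\cB$ be the set of monomials in the generators that are not, on $W$, linear combinations of smaller ones. It is closed under taking divisors, and its elements of weight at most $\mu$ form a basis $\cB_\mu$ of $V_\mu$. For a monomial $\fm$, let $\deg_0\fm$ be its degree in the base generators.
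\end{setting}

On $W$ we have $w_i\equiv b_0y_i\bmod s^Q$. So for $i\geq1$,
\begin{equation}\label{eq:weights}
\xi_i\text{ has coefficients in }V_{(20i-16)A^2+1},\qquad w_i\text{ has coefficients in }V_{(20i-10)A^2}.
\end{equation}
In particular, a coordinate $u$ of order $j$ lies in $V_{\omega(u)}$, where
\begin{equation}\label{eq:omega}
\omega(u)=20A^2\max(1,\lfloor j/Q\rfloor).
\end{equation}

\begin{lem}\label{lem:degree}
Let $x_1,\dots,x_{H(\mu)}\in W\cap\jet_R(S)$. Then $\Delta=\det(\fm(x_l))_{\fm\in\cB_\mu,\,l}$ lies in $k[t]$, and
\[
\deg\Delta\leq An\sum_{\fm\in\cB_\mu}\deg_0\fm+\mu H(\mu).
\]
\end{lem}

\begin{proof}
The first assertion is clear. Put $\Theta(w)=(\Phi(\xi)\,|\,D\Phi(\xi)b)$, a polynomial map of degree at most $A$. A superscript $s$ will indicate that $t$ is replaced by $t+s$ in the coefficients of a polynomial map. Define $w'_i$, of degree less than $Q$ in $s$, by
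\[
\Theta^s(w(s))\equiv\sum_is^{Qi}w'_i\pmod{s^R},
\]
and put
\[
g=\adj(b_0)\,D\Phi^s(\xi_0)^{-1},\qquad y'_i=gw'_i\quad(i\geq1).
\]
Since $\det D\Phi\in K^\times$, the coefficients of $g$ are polynomials of degree at most $A^2$ in the base generators. At the jet of a point $w\in S$, the $w_i'$ are the blocks of the Taylor series of $\Theta(w)$, and $g$ agrees modulo $s^Q$ with the Taylor series of $h^{-1}$. So the coefficients of $y'_i$ take values of degree at most $2A$ on $\jet_R(S)$.

We compare $y_i'$ with $y_i$. Taylor's formula gives, for $i\geq1$,
\[
w'_i\equiv D\Phi^s(\xi_0)w_i+\big(0\,|\,D^2\Phi^s(\xi_0)[\xi_i]\,b_0\big)+\varepsilon_i\pmod{s^Q},
\]
where $\varepsilon_i$ is the $i$-th block of $\Theta^s(\sum_{l<i}s^{Ql}w_l)$. The coefficients of $\varepsilon_i$ are $K$-linear combinations of products of at most $A$ coefficients of $w_0,\dots,w_{i-1}$, whose indices add up to at most $i$. Suppose that $c$ factors of such a product have positive index. By \eqref{eq:weights}, their total weight is $0$ if $c=0$, at most $(20i-30)A^2$ if $c=1$, and at most $(20i-10c)A^2$ if $c\geq2$. In all cases it is at most $(20i-20)A^2$. So in the congruence
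\[
y'_i-y_i\equiv\big(0\,|\,g\,D^2\Phi^s(\xi_0)[\xi_i]\,b_0\big)+g\varepsilon_i\pmod{s^Q},
\]
the last term has coefficients in $V_{(20i-18)A^2}$. By \eqref{eq:weights}, the first term on the right has coefficients in $V_{(20i-14)A^2}$, and its first column is zero. Thus each coefficient of $y_i'$ differs from the corresponding generator by a function of strictly smaller weight.

For $\fm\in\cB_\mu$, let $\fm'$ be obtained by substituting $y_i'$ for $y_i$. Then $\fm'-\fm\in V_{\wt\fm-1}$, so the passage from the $\fm$ to the $\fm'$ is unitriangular, and $\Delta=\det(\fm'(x_l))$. Every generator other than the base ones has weight at least $2A$. Hence $\deg\fm'(x_l)\leq An\deg_0\fm+\mu$, and the lemma follows.
\end{proof}

\subsection{The main inequality}

\begin{prop}\label{prop:main}
Let $Q<R$ be powers of $2$ with $\nu=N'R\leq n$. Let $T\subseteq S$ be $(Q,\rho,E)$-sparse, and put $D_0=160A^2\nu^4E$. Let $W\supseteq\jet_R(T)$ be irreducible, with $I_{D_0}(\jet_R(T))=I_{D_0}(W)$, and let $x\in\jet_R(T)$. Let $\cP$ be a set of primes, good for $(W,x)$, such that $T$ lies in a single class modulo $P^{2R}$ for each $P\in\cP$. Suppose that
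\[
0<\lambda\leq\min\Big(n,\ R\sum_{P\in\cP}\deg P\Big).
\]
Then, with $Q'$ running over powers of $2$ and $C_1$ depending only on $A$,
\[
\sum_{Q\leq Q'\leq R}\rho_W(Q')\leq C_1\,\frac n\lambda\,\rho\,\big(1+\log(1/\rho)\big).
\]
\end{prop}

\begin{proof}
The congruence $\det b_0\equiv1\bmod s^Q$ and the relations expressing sparsity have degree at most $D_0$, so they hold on $W$. We are therefore in Setting \ref{setting}. Put $r=\rho N'Q$. As $\cB$ is closed under taking divisors and is linearly independent on $W$, in each $\fm\in\cB$ at most $r$ base generators have exponent at least $E$.

Choose a transcendence basis $J$ among the coordinates greedily, by increasing order. Then $J$ contains exactly $N'Q'\rho_W(Q')$ coordinates of order less than $Q'$. Put
\[
\sigma(\mu)=\sum_{u\in J}\sum_{e\geq1}H(\mu-e\omega(u)).
\]
We claim that for all $\mu\geq0$,
\begin{equation}\label{eq:eachmu}
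\lambda\sigma(\mu)\leq An\sum_{\fm\in\cB_\mu}\deg_0\fm+\mu H(\mu)+\frac{\lambda\nu\mu^2}{D_0}H(\mu).
\end{equation}
If $\mu>D_0$, this follows from $\sigma(\mu)\leq\nu\mu H(\mu)$. If $\mu\leq D_0$, then $\cB_\mu$ is linearly independent on $\jet_R(T)$, so there are points of $\jet_R(T)$ for which the determinant $\Delta$ of Lemma \ref{lem:degree} is nonzero. They are congruent to $x$ modulo $P^R$ for each $P\in\cP$. Lemmas \ref{lem:local} and \ref{lem:orders} give $\deg\Delta\geq\lambda\sigma(\mu)$, and Lemma \ref{lem:degree} gives \eqref{eq:eachmu}.

We now average over $\mu$. Put $U=20A^2\nu E$, so that $D_0=8\nu^3U$ and $\omega(u)\leq U$ for all $u$. Choose a pair $(\mu,\fm)$ with $\fm\in\cB_\mu$ at random, with probability proportional to $\exp(-\mu/U)$. Regard $\mu-\wt\fm$ as the exponent of one more generator, of weight $1$. The pairs then form a downward closed subset of $\NN^{\nu+1}$. Hence, if $e_a$ is the exponent of the $a$-th generator and $\wt_a$ its weight, lowering $e_a$ shows that
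\begin{equation}\label{eq:tail}
\Pr(e_a\wt_a\geq v)\leq\exp(-v/U)\qquad(v\geq0).
\end{equation}
As $\mu=\sum_ae_a\wt_a$, we get $\EE\mu\leq2\nu U$ and $\EE\mu^2\leq8\nu^2U^2$. For any $v\geq0$ we have
\[
\deg_0\fm\leq\nu E+rv+\sum_a\max(e_a-v,0),
\]
the sum running over the $N'Q$ base generators. Taking $v=U\log(1/\rho)$ and using \eqref{eq:tail}, we find
\[
\EE\deg_0\fm\leq rU\big(2+\log(1/\rho)\big).
\]
Finally, a shift of the index $\mu$ gives
\[
\frac{\sum_\mu\exp(-\mu/U)\sigma(\mu)}{\sum_\mu\exp(-\mu/U)H(\mu)}=\sum_{u\in J}\frac1{\exp(\omega(u)/U)-1}\geq\sum_{u\in J}\frac U{2\omega(u)}.
\]
The average of \eqref{eq:eachmu}, divided by $U$, therefore yields
\[
\frac\lambda2\sum_{u\in J}\frac1{\omega(u)}\leq Anr\big(2+\log(1/\rho)\big)+2\nu+\lambda\ll nr\big(1+\log(1/\rho)\big).
\]
If $u$ has order $j$, the sum of $Q/Q'$ over the powers of two $Q'\geq Q$ with $Q'>j$ is at most $40A^2/\omega(u)$, by \eqref{eq:omega}. Hence $N'Q\sum_{Q'}\rho_W(Q')\leq40A^2\sum_{u\in J}1/\omega(u)$, and the proposition follows.
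\end{proof}

\subsection{Proof of Theorem \ref{thm:framed}}

We may assume that $S$ is nonempty and, since $\#S\leq q^{N'(An+1)}$, that $n$ is large in terms of $A$. Put $d=\lceil n^{1/4}\rceil$ and $\rho_i=32^{-i}$. Let $I$ be the least integer with $\rho_I\leq1/\log n$. Then $I\ll\log\log n$ and $4^I\ll(\log n)^{2/5}$.

For $0\leq i\leq I$ we construct a set $S_i\subseteq S$ and integers $a_i,l_i,E_i$ such that
\[
S_i\text{ is $(Q,\rho_i,E_i)$-sparse for }Q=2^{a_i}\text{ and for }Q=2^{a_i+l_i}.
\]
Sparsity at the lower level bounds the degree of the determinants, and sparsity at the upper level bounds the number of congruence classes. We start from $S_0=S$, $E_0=2$ and $a_0=l_0=\lfloor\frac1{100}\log_2n\rfloor$. The intervals $[a_i,a_i+l_i]$ will be nested and, with $L_i=\log E_i+n^{1/40}$, we shall have
\begin{equation}\label{eq:recursion}
l_i/4\leq l_{i+1}\leq3l_i/4,\qquad L_{i+1}\leq3\cdot2^{l_i}L_i/\rho_{i+1}.
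\end{equation}
These conditions imply, at every stage reached,
\begin{equation}\label{eq:sizes}
l_i\geq4^{-i}l_0\gg(\log n)^{3/5},\qquad L_i\leq2^{4l_0}\exp(O(I^2))L_0\leq n^{1/10}.
\end{equation}

\smallskip
\emph{Choice of a congruence class.} Suppose that stage $i<I$ has been reached. Put $Q=2^{a_i}$, $R=2^{a_i+l_i-1}$ and $\nu=N'R\ll n^{1/50}$. We apply Proposition \ref{prop:selection} to $\jet_R(S_i)$, which we identify with $S_i$, with $n'=An$ and $D_0=160A^2\nu^4E_i$. For $\sim_P$ we take congruence modulo $P^{2R}$ in $S_i$. Let $C_2=1280C_1$, where we may assume $C_1\geq1$, and let $M_1$ be the least integer for which $M=(\nu+1)M_1$ satisfies
\[
\lambda:=MdR/2\geq C_2(i+1)n/l_i.
\]
Then $M_1\geq n^{1/2}$, and by \eqref{eq:sizes},
\begin{equation}\label{eq:lambda}
\lambda\ll(i+1)4^in/\log n,\qquad\lambda\leq n.
\end{equation}
Also $\log D_{\nu+1}=\log E_i+O(\nu\log\nu)\leq L_i$, so $\log G\leq\nu L_i\leq n^{1/8}$. Thus \eqref{eq:hyp} holds. By Lemma \ref{lem:residues} at level $2R$, each relation $\sim_P$ has at most
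\[
(4\nu E_i)^{2\nu}q^{2\rho_i\nu d}\leq q^{4\rho_i\nu d}=:\kappa
\]
classes. We obtain $T$, $x$, $W$ and $\cP$, and we put $S_{i+1}=T$. By part (1) of the proposition and \eqref{eq:lambda},
\begin{equation}\label{eq:loss}
\log_q\frac{\#S_i}{\#S_{i+1}}\leq16N'\rho_i\lambda+n^{1/5}\ll\frac{i+1}{8^i}\,\frac n{\log n}+n^{1/5}.
\end{equation}

\smallskip
\emph{Choice of the new levels.} Proposition \ref{prop:main} applies. As $1+\log(1/\rho_i)\leq4(i+1)$, it gives
\[
\sum_{a_i\leq a<a_i+l_i}\rho_W(2^a)\leq\frac{4C_1}{C_2}\,l_i\rho_i=\frac{l_i}5\cdot\frac{\rho_{i+1}}2.
\]
Each of the intervals $[a_i,a_i+l_i/4]$ and $[a_i+l_i/2,a_i+3l_i/4]$ contains at least $l_i/5$ integers, hence an integer $a$ with $\rho_W(2^a)\leq\rho_{i+1}/2$. Call these two integers $a_{i+1}$ and $a_{i+1}+l_{i+1}$. By Lemma \ref{lem:makesparse}, $S_{i+1}$ has the required sparsity at both levels with
\[
E_{i+1}=\lceil2\nu G^{2/r}\rceil,\qquad r=\rho_{i+1}N'2^{a_{i+1}}.
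\]
Since $\log G\leq\nu L_i$ and $2\nu/r\leq2^{l_i}/\rho_{i+1}$, the conditions \eqref{eq:recursion} hold. This completes the construction.

\smallskip
\emph{The last set.} Let $Q=2^{a_I}$ and take a prime $P$ of degree $\lfloor An/Q\rfloor+1$. The elements of $S_I$ are distinct modulo $P^Q$. By Lemma \ref{lem:residues} and \eqref{eq:sizes},
\[
\log_q\#S_I\ll\rho_In+n^{1/5}\ll n/\log n.
\]
Adding \eqref{eq:loss} for $0\leq i<I$ gives $\log_q\#S\ll n/\log n$.\qed

\section{Points of bounded degree in $\FF_q[t]$}\label{sec:points}

\subsection{The counting theorem}

\begin{thm}\label{thm:main}
Let $m,\delta\geq1$. There is a constant $C=C(m,\delta)$ with the following property. Let $q$ be a prime power, let $1\leq n_1,\dots,n_m\leq n$, and put $\Omega=\prod_i\FF_q[t]_{n_i}$. Let $F=(F_a)$ be a family of polynomials in $m$ variables over $\FF_q\llp t\rrp$, of degree at most $\delta$. Then for every integer $r\geq0$, the set
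\[
S=\big\{x\in\Omega\mid F(x)=0,\ \dim_{\FF_q}\{v\in\Omega\mid dF(x)v=0\}\leq r\big\}
\]
has at most $q^{r+Cn/\log(nq)}$ elements.
\end{thm}

\begin{proof}
Put $n_*=\sum_in_i$. We may assume $r\leq n_*$.

Suppose first that $q\geq n$. The coefficients of the powers of $t$ in the $F_a(x)$ define a subscheme of $\AA_k^{n_*}$, by equations of degree at most $\delta$. Its tangent space at a point of $S$ has dimension at most $r$, so $S$ lies on geometric components of dimension at most $r$. An affine variety of dimension $e$ and degree $D$ has at most $Dq^e$ points over $k$. By B\'ezout's inequality, $\#S\leq\delta^{mn}q^r$. This suffices because $\log(nq)\leq2\log q$.

Suppose now that $q<n$. It is enough to construct an $(A,n)$-framed set with at least $\#S/(2q^{r+2})$ elements, for $A=\max(m,\delta)+2$, and to apply Theorem \ref{thm:framed}. Expanding the coefficients of $F$ in a basis of $k\llp t\rrp$ over $K$ and clearing denominators, we may assume that $F=(F_1,\dots,F_s)$ has coefficients in $k[t]$. This does not change $S$.

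We replace the equations by two random inequalities. Let $\TT=t^{-1}k[[t^{-1}]]$ with its Haar probability measure, and let $\{\cdot\}:k\llp t^{-1}\rrp\to\TT$ be the fractional part. If $u$ is a nonzero vector of polynomials and $\alpha$ is a random vector with entries in $\TT$, then $\{\alpha\cdot u\}$ is uniform in $\TT$. So it has degree less than $-L$ with probability $q^{-L}$, for $L\geq0$.

Put $L_1=n_*-r$ and $L_2=r+2$, and take $\alpha\in\TT^s$ and $\beta\in\TT^m$ at random. For $x\in S$, consider the nonzero $v\in\Omega$ with
\begin{equation}\label{eq:hash}
\deg\{\alpha\cdot dF(x)v\}<-L_1,\qquad\deg\{\beta\cdot v\}<-L_2.
\end{equation}
Separating the cases $dF(x)v\neq0$ and $dF(x)v=0$, we see that their expected number is at most $q^{n_*-L_1-L_2}+q^{r-L_2}\leq1/2$. So we can fix $\alpha$ and $\beta$ such that, for at least half of the $x\in S$, there is no such $v$. Only finitely many digits matter, so we may take $\alpha$ and $\beta$ with entries in $\TT\cap k[t^{-1}]$. By the pigeonhole principle, there is $\gamma\in\TT\cap k[t^{-1}]$ such that a set $S'$ of at least $\#S/(2q^{L_2})$ of these $x$ satisfy $\deg\{\beta\cdot x-\gamma\}<-L_2$.

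Let $f$ be obtained from $\alpha\cdot F$ by replacing each coefficient by its fractional part. For $x\in S'$ and $v\in\Omega$, we have $f(x)\in k[t]$ and $\{df(x)v\}=\{\alpha\cdot dF(x)v\}$. With $N=m+2$, define
\[
\Phi(x,z_1,z_2)=\big(t^{-n_1}x_1,\dots,t^{-n_m}x_m,\ t^{L_1}(f(x)-z_1),\ t^{L_2}(\beta\cdot x-\gamma-z_2)\big).
\]
Then $\det D\Phi=t^2$. To $x\in S'$ attach $\xi=(x,z_1,z_2)$, where $z_1=f(x)$ and $z_2$ is the polynomial part of $\beta\cdot x-\gamma$. We have $\deg\Phi(\xi)<0$, and both $\xi$ and $D\Phi(\xi)^{-1}$ have degree at most $\delta n$.

Since \eqref{eq:hash} has no nonzero solution, the lattice $D\Phi(\xi)k[t]^N$ has no nonzero vector of negative degree. By Mahler's reduction theory \cite{Mah}, it has a basis whose degrees add up to $\deg\det D\Phi=2$. Each of these degrees therefore lies between $0$ and $2$. After scaling one vector by a constant, the basis consists of the columns of $h=D\Phi(\xi)b$ for some $b\in\SL_N(k[t])$. Then $\deg h\leq2$, the matrix $h^{-1}=t^{-2}\adj(h)$ has degree at most $0$, and $\deg b\leq\delta n+2$. So the pairs $(\xi,b)$, one for each $x\in S'$, form an $(A,n)$-framed set.
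\end{proof}

Theorem \ref{A} is the case $n_1=\dots=n_m=n$.

\begin{cor}\label{cor:congruences}
Let $g\in\FF_q[t]$ be nonzero, and let $F$ be a family of polynomials over $\FF_q[t]$ in $m$ variables, of degree at most $\delta$. The number of $x\in\FF_q[t]_n^m$ such that $F(x)\equiv0\bmod g$, and such that $dF(x)v\equiv0\bmod g$ has at most $q^r$ solutions $v\in\FF_q[t]_n^m$, is at most $q^{r+Cn/\log(nq)}$, with $C=C(m,\delta)$.
\end{cor}

\begin{proof}
Replacing $F$ by a basis of the $k[t]$-module it spans, we may assume that it has at most $\binom{m+\delta}{m}$ members. Reduce their coefficients modulo $g$. Apply Theorem \ref{thm:main} to the equations $F_a(x)=gz_a$, with $z_a\in k[t]_{\delta n}$. The bound on $\deg z_a$ is automatic, both for these equations and for their linearizations.
\end{proof}

\subsection{Optimality}

\begin{prop}\label{prop:optimal}
There are absolute constants $c>0$ and $n_0$ such that, for every $q$ and every $n\geq n_0$, there are $f\in\FF_q[t]$ and $r\geq1$ for which the curve $xy=f$ has at least $q^{r+cn/\log(nq)}$ points in $\FF_q[t]_n^2$ with tangent space of dimension $r$.
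\end{prop}

\begin{proof}
Let $d$ be the least integer with $q^d\geq4n$, and put $j=\lfloor(n-1)/d\rfloor$. There are at least $2j$ primes of degree $d$. Let $f$ be the product of $2j$ of them. Taking for $x$ a constant multiple of a product of $j$ of these, we get at least $(q-1)2^j$ points with $x,y$ coprime of degree $jd$. The tangent space consists of the multiples of $(x,-y)$ of degree less than $n$, so it has dimension $r=n-jd\leq d$. As $q^d<4nq$, the number of points is at least $q^r2^j/(8n)$. It remains to note that $d<\log(4nq)/\log q$, so that $j\gg n\log q/\log(nq)\gg n/\log n$ for large $n$.
\end{proof}

\section{Free points of bounded height}\label{sec:free}

\subsection{Projective varieties}

Let $X\subseteq\PP^m_K$ be a smooth projective variety. A point $x\in X(K)$ has coprime coordinates in $k[t]$, unique up to $k^\times$. Their largest degree $h(x)$ is the degree of the corresponding morphism $\varphi_x:\PP^1_k\to\PP^m_k$. Let $\cT_x$ be the subbundle of $\varphi_x^*T_{\PP^m}$ whose generic fibre is the tangent space of $X$ at $x$.

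\begin{thm}\label{thm:projective}
Suppose that $X$ is cut out, as a scheme, by forms of degree at most $\delta$. For $n\geq1$ and $r\geq0$,
\[
\#\{x\in X(K)\mid h(x)=n-1,\ h^0(\cT_x)\leq r\}\leq2q^{r+Cn/\log(nq)},
\]
where $C$ depends only on $m$ and $\delta$.
\end{thm}

\begin{proof}
Consider the Euler sequence $0\to\cO\to\cO(n-1)^{m+1}\to\varphi_x^*T_{\PP^m}\to0$. The preimage $\cE_x$ of $\cT_x$ is the kernel of the Jacobian matrix of the forms at the coordinate vector of $x$. So $H^0(\cE_x)$ is the space $T_x$ of Theorem \ref{A} for the affine cone. Since $H^1(\PP^1,\cO)=0$, it has dimension $1+h^0(\cT_x)$. Apply Theorem \ref{A} to the cone and divide by $q-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $e=\dim X$, and let $\gamma$ be the Gauss map of $X$ followed by the Pl\"ucker embedding. Then
\[
\deg\cT_x=\deg\cE_x=(e+1)h(x)-h(\gamma(x)).
\]
Since $\gamma^*\cO(1)\simeq\omega_X(e+1)$, this equals $\log_qH(x)+O(1)$. If $x$ is free and $H(x)\leq B$, it follows that
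\[
h^0(\cT_x)=\deg\cT_x+e\leq\log_qB+O(1).
\]
Also $h(x)=O(\log B)$, because $\omega_X^{-1}$ is ample. Summing Theorem \ref{thm:projective} over the possible values of $h(x)$ gives the result.
\end{proof}

\begin{remark}
The size of the error term has a consequence for fields of definition. Let $X$ be smooth and projective over $\FF_q$, and call a rational curve on $X_{\overline\FF_q}$ rigid if its normalization $\varphi$ satisfies $h^0(\varphi^*T_X)=3$. By Theorem \ref{thm:projective}, at most $\exp(O_{X,q}(jn/\log n))$ rigid curves of degree $n\geq2$ are defined over $\FF_{q^j}$. So if there are at least $e^{cn}$ rigid curves of degree $n$ in all, then almost all of them have a field of definition of degree $\gg_{X,q,c}\log n$ over $\FF_q$, as $n\to\infty$.
\end{remark}

\end{document}
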